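# Finite axiomatization without new countable models

Claude

*Autonomous unpublished manuscript*

**Abstract.** From any computably enumerable first-order theory $T$ we compute a single sentence $\sigma$ with the following property. Every model of $\sigma$ has a model of $T$ as a definable part, and passing to this part is a bijection between the isomorphism types of countable models of $\sigma$ and those of $T$. In particular, every decidable $\aleph_0$-categorical theory is interpretable in a finitely axiomatizable $\aleph_0$-categorical theory. We deduce that the Ryll-Nardzewski function of a finitely axiomatizable theory can have any c.e. degree. We also solve Vaught's 1960 problem on the schemata valid in all complete finitely axiomatizable theories.

## 1. Introduction

How much of the behaviour of a computably enumerable (c.e.) theory can a single sentence reproduce? Three general results are known.

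* Kleene [Kl] and Craig and Vaught [CV] showed that a c.e. theory in a finite language, without finite models, has a finitely axiomatizable conservative extension. Their extensions do not preserve completeness.
* Hanf [Ha1, Ha2] and Peretyat'kin [Pe] showed that the Lindenbaum algebra of a c.e. theory is computably isomorphic to that of a finitely axiomatizable theory. Peretyat'kin's universal construction also preserves many properties of completions, among them $\omega$-stability and the existence of a prime model. It cannot preserve $\aleph_0$-categoricity, because no $\aleph_0$-categorical $\omega$-stable theory with infinite models is finitely axiomatizable [CHL].
* Hrushovski showed that every $\aleph_0$-categorical structure is interpretable in an $\aleph_0$-categorical structure with a finite language [Ho, §7.4]. Ivanov [Iv] studied the effective content of this encoding and extended it to certain Ehrenfeucht theories. These constructions use infinitely many axioms.

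We show that one axiom suffices, with no change in the classification of countable models. Below, $T$ is a c.e. theory in a computable, possibly infinite, language $L_T$ with equality. "Countable" includes finite.

**Theorem 1.1.** *There is a finite relational language $L_0$, containing a unary predicate $P$, with the following property. From an index for $T$ one can compute an $L_0$-sentence $\sigma$, and $L_0$-formulas that define in each $N\models\sigma$ an $L_T$-structure $P(N)$ with universe $P^N$, such that:*

1. *$P(N)\models T$ for every $N\models\sigma$, and every countable model of $T$ is $P(N)$ for some countable $N\models\sigma$.*
2. *If $N,N'\models\sigma$ are countable, then every isomorphism $P(N)\to P(N')$ extends to an isomorphism $N\to N'$.*
3. *From an $L_0$-formula $\varphi(\bar x)$, possibly a sentence, one can compute an $L_T$-formula $\varphi^\flat(\bar x)$ such that, for all $N\models\sigma$ and all $\bar a$ in $P(N)$,*
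$$N\models\varphi(\bar a)\iff P(N)\models\varphi^\flat(\bar a).$$

*All models of $\sigma$ are infinite.*

By (1) and (2), $N\mapsto P(N)$ is a bijection on isomorphism types of countable models. By (1) and (3), $\varphi\mapsto\varphi^\flat$ is a computable isomorphism of Lindenbaum algebras, so $\sigma$ is complete exactly when $T$ is. The proof does not use the Hanf–Peretyat'kin theorem. The essential new assertion is (2).

**Corollary 1.2.** *Every complete decidable theory is interpretable in a complete finitely axiomatizable theory with the same number of countable models. In particular, every decidable $\aleph_0$-categorical theory is interpretable in a finitely axiomatizable $\aleph_0$-categorical theory.*

Here and below, $\aleph_0$-categorical theories are understood to be complete. Complete finitely axiomatizable theories are decidable, so for finite languages the hypothesis of decidability is necessary.

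Hirschfeldt, Towsner and Weinstein [HTW] study the set $\mathsf V(T)$ of *validities* of $T$. These are the equality-free relational sentences all of whose substitution instances are theorems of $T$. Let $\mathsf V_{\rm dec}$ be the intersection of the sets $\mathsf V(T)$ over all decidable theories, and $\mathsf V_{\rm fa}$ the intersection over all complete finitely axiomatizable theories. Vaught [Va] asked for the arithmetical complexity of both sets. In [HTW] the first is shown to be $\Pi^0_3$-complete, and the second problem is recorded as open.

Write $\mathrm{RN}_T(n)$ for the number of $n$-types of $T$. An *Ehrenfeucht theory* is a complete theory with finitely many countable models, but more than one.

**Corollary 1.3.**

* (a) *$\mathsf V_{\rm fa}=\mathsf V_{\rm dec}$. Hence $\mathsf V_{\rm fa}$ is $\Pi^0_3$-complete.*
* (b) *For every c.e. degree $\mathbf a$ there is a finitely axiomatizable $\aleph_0$-categorical theory $F$ such that $\mathrm{RN}_F$ and $\mathsf V(F)$ have degree $\mathbf a$.*
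* (c) *The set of $L_0$-sentences axiomatizing an $\aleph_0$-categorical theory is $\Pi^0_3$-complete. The set of those axiomatizing an Ehrenfeucht theory is $\Pi^1_1$-complete.*
* (d) *For each $n\ge3$, some complete finitely axiomatizable theory has exactly $n$ countable models. If Vaught's conjecture on the number of countable models holds for single first-order sentences, then it holds for all c.e. theories.*

Part (a) does not use assertion (2) of the theorem, and it can probably also be extracted from the interpretations in [Pe]. The proofs of the other parts do use (2).

### Outline

Over each countable $M\models T$ we build a Fraïssé limit, arranged in layers along a dense linear order. Each layer has names for everything below it. Finitely generated substructures are finite over $M$, and a back-and-forth argument gives (2). As in Hrushovski's encoding, complicated information is attached only to long tuples of distinct elements.

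The limit has a natural infinite axiomatization by universal axioms and extension axioms. We reduce both families to finitely many axioms by using *links* between layers. A link trades one step of an induction for one move upward.

* A computation that finds a violated universal axiom can be replayed with one layer per step. Its last step contradicts a single axiom.
* Witnesses for the extension axioms come from functions $f_m$ of all arities. A link expresses $f_{m+1}$ in terms of $f_m$ in a higher layer, so closure under $f_2$ gives closure under every $f_m$.

There is no top layer, so these arguments also apply to the auxiliary structure itself.

## 2. Machines

In this section languages are finite and relational, without $0$-ary symbols, and empty structures are allowed.

The *pullback* $p^*S$ of a $\Sigma$-structure $S$ along a map $p:C\to S$ is the structure on $C$ in which $R(\bar x)$ holds iff $S\models R(p\bar x)$.

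An *operation* $\Theta$ with $k$ parameters assigns to each $R\in\Sigma$ a quantifier-free, equality-free $\Sigma$-formula $\theta_R(\bar x,y_1,\dots,y_k)$. For $\bar a\in S^k$, the structure $\Theta(S,\bar a)$ has the same universe as $S$, with $R$ defined by $\theta_R(\bar x,\bar a)$. Operations commute with pullbacks:
$$p^*\Theta(S,p\bar a)=\Theta(p^*S,\bar a).\tag{2.1}$$

A *machine* for a language $\Delta$ consists of a language $\Sigma\supseteq\Delta\cup\{\approx,H\}$ and a finite set of operations on $\Sigma$-structures. Here $\approx$ is a new binary symbol and $H$ is a new unary symbol. The *initial configuration* $D^\circ$ of a $\Delta$-structure $D$ interprets $\approx$ as equality and the other new symbols as empty.

A $\Sigma$-structure is *safe* if no sequence of zero or more operations, with any parameters, leads from it to a structure in which $H$ is nonempty.

**Lemma 2.1.** *From an index for a c.e. set $\Phi$ of existential $\Delta$-sentences one can compute a machine, all of whose operations have one parameter, such that for every $\Delta$-structure $D$:*

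* (a) *if $D$ satisfies no member of $\Phi$, then $D^\circ$ is safe;*
* (b) *if $D$ is infinite and satisfies a member of $\Phi$, then $D^\circ$ is not safe.*

*Proof.* First allow several parameters. The relations in $\Delta\cup\{\approx\}$ never change. A control state is stored in unary relations, each either full or empty. Every operation checks a quantifier-free condition on its parameters and does nothing if the check fails.

In its first phase the machine builds an arbitrary list $a_0,\dots,a_n$ of distinct elements, recorded in relations Used, First, Last and Next. One operation starts the list. A second takes the last element and an unused element as parameters, and appends the latter. A third ends the phase.

In its second phase the machine runs a counter program. A counter with value $i$ is stored as the unary relation $\{a_i\}$. Besides increments, decrements and zero tests, the program may test whether $R(a_{i_1},\dots,a_{i_r})$ holds, where $R\in\Delta$ and the $i_j$ are the values of specified counters. Each instruction is an operation whose parameters are the elements marked by the relevant counters and, if needed, a neighbour in the list. The run is stuck if a counter would exceed $n$.

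The program searches for a sentence of $\Phi$ and indices of witnesses for it. If it finds them, it makes $H$ full. This gives (a). For (b), choose an infinite list of distinct elements containing witnesses. The search succeeds on this list using only finitely many counter values, so it succeeds on a finite initial segment.

Now let $\Theta$ have $k\ge2$ parameters. For each changeable $R$ and each $0<i<k$, add a symbol $R^{\Theta,i}(\bar x,y_{i+1},\dots,y_k)$. Write $R^{\Theta,0}$ for $\theta_R$ and $R^{\Theta,k}$ for $R$. Replace $\Theta$ by $k$ operations, each with one parameter $a$. The $i$-th sets
$$R^{\Theta,i}(\bar x,y_{i+1},\dots,y_k):=R^{\Theta,i-1}(\bar x,a,y_{i+1},\dots,y_k)$$
for all changeable $R$ at once, and changes nothing else. Performing these in order performs $\Theta$, so (b) persists.

In whatever order the new operations are performed, the following invariant is preserved. The old relations form a configuration reachable from $D^\circ$ by the old machine. So do the relations $R^{\Theta,i}(\,\cdot\,,\bar b)$, together with the unchanging ones, for each fixed $\Theta$, $i$ and $\bar b$. The invariant holds initially, when all these configurations equal $D^\circ$. So (a) persists. ∎

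We add to every such machine a ternary symbol $E$, **which is full in the initial configuration**. Each operation updates $E$ by
$$\theta_E(x_1,x_2,x_3,y)=\bigwedge\{E(w_1,w_2,w_3):w_1,w_2,w_3\in\{x_1,x_2,x_3,y\}\}.$$
The other updates do not mention $E$, so Lemma 2.1 is unaffected. If $E$ is full, it stays full.

A *clique* is a subset $C$ with $C^3\subseteq E$. A finite $\Sigma$-structure is *admissible* if all its cliques, with the induced structure, are safe. Admissibility is decidable, because operations do not change the universe.

**Lemma 2.2.**

* (a) *Finite safe structures are admissible. Admissibility is preserved by operations and by pullbacks to finite sets.*
* (b) *If at most three admissible structures agree on their pairwise intersections, then their union is admissible and extends each of them.*
* (c) *No element of an admissible structure satisfies $E(x,x,x)\wedge H(x)$.*

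*Proof.* (a) By (2.1), pullbacks of safe structures are safe. This gives the first claim. A clique of $p^*S$ maps onto a clique of $S$, so pullbacks preserve admissibility. If $C$ is a nonempty clique of $\Theta(S,a)$, then $C\cup\{a\}$ is a clique of $S$, hence safe. It remains safe after applying $\Theta$ with parameter $a$ and restricting to $C$.

(b) In the union, a relation holds of a tuple iff it holds in one of the given structures. By the agreement hypothesis, the union extends each of them. Suppose a clique lies in none of the three universes, and choose an element $x_i$ of it outside the $i$-th. Then $E(x_1,x_2,x_3)$ fails, a contradiction.

(c) Otherwise $\{x\}$ would be an unsafe clique. ∎

## 3. Layered structures

### 3.1. Definition

Fix for the moment a machine with language $\Sigma$ and one-parameter operations. Let $M$ be an $L_T$-structure. A *layered structure over $M$* is partitioned by unary predicates into
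$$P,\quad\{\bot\},\quad I\ (\text{levels}),\quad X\ (\text{inputs}),\quad Y\ (\text{outputs}),\quad Z\ (\text{links}),\quad B\ (\text{truth values}).$$
The element $\bot$ is a constant. Every function takes the value $\bot$ outside the domain specified for it.

The set $P$ is the universe of $M$. It carries a relation symbol for each $L_T$-formula, interpreted as in $M$; sentences get $0$-ary symbols. The set $I$ is linearly ordered by $<$.

Each element $a$ of $X\cup Y\cup Z\cup B$ has a level $\lambda(a)\in I$. The elements of level $u$ form the *layer* $X_u\cup Y_u\cup Z_u\cup B_u$. Each input has one *tag*. Each output and each link has an ordered pair of tags. Tags are levels strictly below the level of the element, and they are given by functions $\tau_1,\tau_2$. Write $X^s_u$ for the set of inputs with level $u$ and tag $s$.

The *support* of an element of a layer consists of its level and its tags. The support of a level $u$ is $\{u\}$. Elements of $P\cup\{\bot\}$ have empty support. Thus every support has at most three elements.

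Each layer $u$ has the following further structure.

**(L1) Names.** There is a function $\nu$ on $X_u^3$. Its value at $(x_1,x_2,x_3)$ may be any element whose support is contained in the set of tags of $x_1,x_2,x_3$.

**(L2) Outputs.** For each $m\ge2$, a function $f_m$ assigns an output of level $u$ to every injective tuple $\bar x\in X_u^m$. The tags of $f_m(\bar x)$ are those of $x_1$ and $x_2$. An output $y$ with tags $(s,t)$ has a value $v(y)\in X^s_t\cup\{\bot\}$.

**(L3) Links.** A link $\ell\in Z_u$ with tags $(s,t)$ has a *parameter* $\gamma(\ell)\in X^s_t$. We say that $\ell$ goes *from $u$ to $t$*. For $a\in X_u\cup Y_u$, the element $\ell a$ is either $\bot$ or an element of level $t$ with the same sort and tags as $a$. Put $\operatorname{dom}\ell=\{x\in X_u:\ell x\ne\bot\}$.

**(L4) Truth values.** $B_u$ is a Boolean algebra with $0_u\ne1_u$, where $0_u$ and $1_u$ are functions of $u$. It comes with:

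* a homomorphism $\varepsilon_u:B_u\to2$, coded by a unary predicate;
* a function $[R]:X_u^k\to B_u$ for each $k$-ary $R\in\Sigma$;
* a homomorphism $h_{\ell,\Theta}:B_u\to B_t$ for each operation $\Theta$ and each link $\ell$ from $u$ to $t$, coded by one binary function symbol for each $\Theta$.

We extend the notation $[R]$ to quantifier-free, equality-free formulas using the Boolean operations. A *point* of $B_u$ is a homomorphism $\omega:B_u\to2$. Its *stalk* $S_\omega$ is the $\Sigma$-structure on $X_u$ in which $R(\bar x)$ holds iff $\omega([R](\bar x))=1$.

Let $L$ be the whole language. Let $L_0$ consist of the seven sort predicates, the order $<$, and the graphs of
$$\lambda,\quad\tau_1,\quad\tau_2,\quad\nu,\quad f_2,\quad v,\quad\gamma,\quad(\ell,a)\mapsto\ell a.$$
We regard $L_0$-formulas as $L$-formulas. Note that $L_0$ depends neither on $T$ nor on the machine.

Substructures of layered structures are required to contain $P$, and embeddings are required to fix $M$ pointwise. Write $\langle\bar a\rangle$ for the substructure generated by $P$ and a finite tuple $\bar a$. Write $A_{<u}$ for the substructure of $A$ consisting of the elements whose support lies below $u$. A layered structure is *small* if it has only finitely many elements outside $P$.

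**Lemma 3.1.** *The levels of $\langle\bar a\rangle$ are those in the supports of the entries of $\bar a$. The number of its elements outside $P$ has a bound computable from $|\bar a|$ and the machine.*

*Proof.* The support of a function value is contained in the union of the supports of its arguments. This proves the first claim, and shows that there are at most $3|\bar a|$ levels.

Bound the sizes of the layers from the top down. A layer is generated by the entries of $\bar a$ in it, together with values of functions on higher layers, using the $f_m$, the $[R]$ and the Boolean operations. These functions create no inputs or links. There are finitely many injective tuples from a finite set of inputs, and finitely generated Boolean algebras are finite. Both bounds are computable. ∎

### 3.2. The class $\mathcal K(M)$

Let $\Delta$ have a $3k$-ary symbol $R^*$ for each $k$-ary $R\in L_0\cup\{=\}$. In a layered structure, let $D_u$ be the $\Delta$-structure on $X_u$ given by
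$$R^*(\bar x_1,\dots,\bar x_k)\iff R(\nu\bar x_1,\dots,\nu\bar x_k).$$

Let $U_e$ be the $e$-th c.e. set of universal $L_0$-sentences. Translate the negations of its members into existential $\Delta$-sentences, replacing each variable by a triple and each $R$ by $R^*$. Then $D_u$ satisfies one of the translations iff some tuple of elements named in layer $u$ violates a member of $U_e$.

Use the machine that Section 2 provides for these translations. The definitions below depend on $e$, which we fix in §3.3.

Choose, computably in $e$, a sequence $(\psi_m)_{m\ge2}$ of quantifier-free $L$-formulas with two properties. The variables of $\psi_m$ are among $w$ and the $z_{ijk}$ with $1\le i,j,k\le m$. Every quantifier-free formula in $w$ and the variables $z_{ijk}$ occurs infinitely often.

Let $\bar x\in X_u^m$ be injective, with $m\ge2$. Put $\bar c=(\nu(x_i,x_j,x_k))_{i,j,k\le m}$, and let $s,t$ be the tags of $x_1,x_2$. A *solution* for $\bar x$ is an input $w$ with tag $s$ and level $t$ that satisfies $\psi_m(\bar c,w)$. Call $\bar x$ *solvable* if $\langle\bar c,s,t\rangle$ has an extension in $\mathcal K(M)$, with the same levels, that contains a solution.

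The class $\mathcal K(M)$ consists of the small layered structures over $M$ that satisfy the following conditions at every level $u$.

**(K1)** The stalk of every point of $B_u$ is admissible.

**(K2)** $S_{\varepsilon_u}=D_u^\circ$.

**(K3)** For all $\ell\in Z_u$, all operations $\Theta$, all $R\in\Sigma$ and all tuples $\bar x$ from $\operatorname{dom}\ell$,
$$h_{\ell,\Theta}([R](\bar x))=[\theta_R](\ell\bar x,\gamma(\ell)).$$

**(K4)** If $\ell\in Z_u$, $m\ge2$, $\bar x\in(\operatorname{dom}\ell)^m$, and $(\ell\bar x,\gamma(\ell))$ is injective, then
$$\ell f_m(\bar x)=f_{m+1}(\ell\bar x,\gamma(\ell)).$$

**(K5)** If $\bar x\in X_u^m$ is solvable, then $v(f_m(\bar x))$ is a solution for $\bar x$.

This is a definition by recursion on the number of levels, since all levels of $\langle\bar c,s,t\rangle$ lie below $u$.

For a link from $u$ to $t$, condition (K3) is equivalent to requiring, for each point $\omega$ of $B_t$,
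$$S_{\omega\circ h_{\ell,\Theta}}\restriction\operatorname{dom}\ell=\ell^*\Theta(S_\omega,\gamma(\ell)).\tag{3.1}$$

The class $\mathcal K(M)$ is closed under substructures; for (K1), use that points of a subalgebra extend to the whole algebra. It contains the structure $M\cup\{\bot\}$ with no levels. It is closed under inserting, at any position, a new level with a *trivial layer*, that is, a layer consisting only of $0_u$ and $1_u$.

**Lemma 3.2.** *Uniformly in $e$, one can compute:*

* (a) *for each length of $\bar z$, a quantifier-free $L$-formula expressing $\langle\bar z\rangle\in\mathcal K(M)$;*
* (b) *for each quantifier-free $\psi(\bar z,w)$, a quantifier-free $L$-formula $\psi^\exists(\bar z)$ expressing that $\langle\bar z\rangle$ has an extension in $\mathcal K(M)$ containing some $w$ with $\psi(\bar z,w)$;*
* (c) *for each universal $L_0$-sentence $\chi$, an $L_T$-sentence that is true in $M$ iff $\chi$ holds in all members of $\mathcal K(M)$.*

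*The formulas in (a) and (b) have the stated meaning in every layered structure over every $M$.*

*Proof.* A *shape* $\delta$ is a finite table describing the part outside $P$ of a small layered structure, with each value of $\nu$ that lies in $P$ replaced by a variable. Substituting a tuple $\bar p$ from $M$ for these variables gives a structure $\delta[\bar p]$. Up to renaming there are finitely many shapes of each size, and they can be listed effectively.

For given shapes, each of the following is effectively expressible by an $L_T$-formula in the elements of $M$ involved:

* each of (K1)–(K4);
* the truth of a given quantifier-free formula at specified elements;
* the assertion that a specified map between two shapes gives an embedding.

By induction on the number of levels of $\delta$, we compute an $L_T$-formula $\kappa_\delta(\bar p)$ expressing $\delta[\bar p]\in\mathcal K(M)$. Only solvability needs comment. By closure under substructures, it suffices to consider extensions generated by one extra element. Lemma 3.1 bounds their size. So solvability is a finite disjunction of formulas $\exists\bar q\,(\kappa_{\delta'}(\bar q)\wedge\rho(\bar p,\bar q))$. Here $\delta'$ has fewer levels than $\delta$, and $\rho$ says that a specified map is an embedding and a specified element is a solution.

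The same kind of disjunction expresses the condition in (b), once the shape of $\langle\bar z\rangle$ is given. The case $w\in P$ uses one more quantifier over $M$. By Lemma 3.1, the elements of $\langle\bar z\rangle$ outside $P$, and its values of $\nu$, are given by a computable finite list of terms. So the possible shapes of $\langle\bar z\rangle$ are distinguished by quantifier-free formulas. Every $L_T$-formula is atomic in $L$, and (a) and (b) follow.

For (c), if $\chi$ has $n$ variables, it suffices to check the members generated by $n$ elements. These have a computable finite set of possible shapes. ∎

### 3.3. Choice of the machine

Let $U'_e$ be the set of universal $L_0$-sentences that hold in all members of $\mathcal K(M)$ for all $M\models T$, where $\mathcal K(M)$ is defined using $e$. By Lemma 3.2(c) and the completeness theorem, $U'_e$ is c.e., uniformly in $e$ and $T$.

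By the recursion theorem we can compute from $T$ an index $e$ with $U_e=U'_e$. Fix this $e$ and put $U=U_e$. Lemmas 2.1(a) and 2.2(a) now give:

> **(∗)** Let $M\models T$ and $W\in\mathcal K(M)$. For any finite set $X_u$ and any map $\nu:X_u^3\to W$, the resulting initial configuration $D_u^\circ$ is admissible.

Indeed, $W\models U$, so no tuple of named elements violates a member of $U$.

## 4. Amalgamation

Throughout this section, $M\models T$.

**Proposition 4.1.** *Any embeddings $A_0\to A_1$ and $A_0\to A_2$ in $\mathcal K(M)$ have an amalgam in $\mathcal K(M)$ in which every level comes from $A_1$ or $A_2$.*

*Proof.* Amalgamate the orders of levels, and insert the missing levels into all three structures with trivial layers. We may thus assume that all three have the same $n$ levels. We use induction on $n$. The case $n=0$ is trivial.

Let $u$ be the top level. By induction, amalgamate the structures $(A_i)_{<u}$ to obtain $W\in\mathcal K(M)$ with $n-1$ levels. We build layer $u$ over $W$, keeping all the structure of $A_1$ and $A_2$.

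*Inputs and links.* Take the unions of the inputs, of the links and of the outputs of level $u$ in $A_1$ and $A_2$, disjointly over $A_0$. Call a tuple of these elements *mixed* if it lies neither in $A_1$ nor in $A_2$. Put $\nu=\bot$ on mixed triples, and $\ell a=\bot$ on mixed pairs $(\ell,a)$. Thus a link in $A_i\setminus A_0$ has its domain inside $A_i$.

*Outputs.* For each mixed injective tuple $\bar x$ of inputs, add a fresh output $f_m(\bar x)$. Define $\ell f_m(\bar x)$ by (K4) when the hypothesis of (K4) holds, and as $\bot$ otherwise. This respects tags. Each instance of (K4) at level $u$ either lies inside some $A_i$ or concerns a fresh output, so (K4) holds.

Treat the finitely many solvable mixed tuples $\bar x$ in turn. Choose an extension of $\langle\bar c,s,t\rangle$ that witnesses solvability. By induction, amalgamate it with $W$ over $\langle\bar c,s,t\rangle$, adding no levels. Replace $W$ by this amalgam, and let $v(f_m(\bar x))$ be the solution so obtained. Put $v=\bot$ on the other fresh outputs. Solvability and being a solution are invariant under embeddings, so (K5) holds for all tuples. From now on $W$ is fixed.

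*Truth values.* Let $\Omega$ be the finite set of triples $(\omega_1,\omega_2,S)$ such that:

* $\omega_i$ is a point of $B_u^{A_i}$, and $\omega_1,\omega_2$ agree on $B_u^{A_0}$;
* $S$ is an admissible structure on $X_u$ extending $S_{\omega_1}$ and $S_{\omega_2}$.

Let $B_u$ be the power set of $\Omega$. Let $[R](\bar x)$ be the set of triples with $S\models R(\bar x)$. Send $b\in B_u^{A_i}$ to the set of triples with $\omega_i(b)=1$. These two homomorphisms agree on $B_u^{A_0}$ and preserve the functions $[R]$.

They are also injective. Given $\omega_1$, extend its restriction to $B_u^{A_0}$ to a point $\omega_2$. Then $(\omega_1,\omega_2,S_{\omega_1}\cup S_{\omega_2})\in\Omega$ by Lemma 2.2(b). So every $\omega_1$ occurs in a triple, and by symmetry so does every $\omega_2$.

The points of $B_u$ correspond to the triples in $\Omega$, and the stalk of a triple is its third coordinate. This gives (K1). By (∗) and (K2) in the $A_i$, the triple $(\varepsilon_u^{A_1},\varepsilon_u^{A_2},D_u^\circ)$ lies in $\Omega$. Take it as $\varepsilon_u$. This gives (K2).

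*Homomorphisms.* Fix a link $\ell$ from $u$ to $t$ and an operation $\Theta$. To each point $\omega$ of the finite algebra $B_t^W$ we assign a triple $\hat\omega\in\Omega$. We then define the homomorphism $h_{\ell,\Theta}$ by
$$\omega(h_{\ell,\Theta}(b))=1\iff\hat\omega\in b.$$
Whenever $\ell\in A_i$, the $i$-th coordinate of $\hat\omega$ will be $\omega_i:=\omega\circ h^{A_i}_{\ell,\Theta}$. This ensures that $h_{\ell,\Theta}$ extends $h^{A_i}_{\ell,\Theta}$.

If $\ell\in A_i\setminus A_0$, choose any triple with this $i$-th coordinate. Then (K3) holds because $\operatorname{dom}\ell\subseteq A_i$.

If $\ell\in A_0$, then $\omega_1$ and $\omega_2$ agree on $B_u^{A_0}$. Consider the three structures
$$S_{\omega_1},\qquad S_{\omega_2},\qquad\ell^*\Theta(S_\omega,\gamma(\ell)),$$
with universes $X_u^{A_1}$, $X_u^{A_2}$ and $\operatorname{dom}\ell$. They are admissible by (K1) and Lemma 2.2(a). The first two agree on $X_u^{A_0}$. Each of them agrees with the third on their intersection, by (K3) in $A_1$ and $A_2$. By Lemma 2.2(b), their union $S$ is admissible. Put $\hat\omega=(\omega_1,\omega_2,S)$. Then (3.1) holds, and hence so does (K3). ∎

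**Lemma 4.2.** *Let $W\in\mathcal K(M)$, and let $u$ be a new level above those of $W$. Prescribe finite sets $X_u$ and $Z_u$, their tags, the values of $\nu$ and $\gamma$ in $W$, and the actions of the links on $X_u$, subject only to the rules of §3.1. Then some extension of $W$ in $\mathcal K(M)$ has these data at level $u$.*

*Proof.* Add outputs as in the preceding proof, treating every tuple as mixed and enlarging $W$ by Proposition 4.1. This gives (K4) and (K5).

Let $\Omega$ be the set of all admissible structures on $X_u$. Let $B_u$ be its power set, with $[R](\bar x)=\{S:S\models R(\bar x)\}$. By (∗), we may take $D_u^\circ$ as $\varepsilon_u$. This gives (K1) and (K2).

Define $h_{\ell,\Theta}$ as before. This time, let $\hat\omega$ be $\ell^*\Theta(S_\omega,\gamma(\ell))$, extended to $X_u$ with no further tuples in any relation. This structure is admissible, because the added elements lie in no clique. Then (3.1) holds. ∎

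## 5. The generic theory

Let $T^*$ be the $L$-theory whose axioms say:

* the structure is layered over a model $M$ of $T$;
* $\langle\bar z\rangle\in\mathcal K(M)$ for every finite tuple $\bar z$;
* $\forall\bar z\,(\psi^\exists(\bar z)\to\exists w\,\psi(\bar z,w))$, for every quantifier-free $\psi$.

The converse of the last implication follows from the second group of axioms. So **$T^*$ has effective quantifier elimination**.

The isomorphism type of $\langle\bar a,b\rangle$ over $\langle\bar a\rangle$ is described by one quantifier-free formula with parameters from $\bar a$ and $M$. Adding generators one at a time, we obtain the **extension property**: if $\bar a$ lies in a model $N$ of $T^*$, then every extension of $\langle\bar a\rangle$ in $\mathcal K(M)$ embeds into $N$ over $\langle\bar a\rangle$.

**Proposition 5.1.** *Assertions (1)–(3) of Theorem 1.1 hold with $T^*$ in place of $\sigma$. The universal $L_0$-consequences of $T^*$ are exactly the members of $U$.*

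*Proof.* Let $M\models T$ be countable, and name its elements by constants. Then $\mathcal K(M)$ is a class of finitely generated structures with countably many isomorphism types. It is closed under substructures and has amalgamation. It has joint embedding, because $M\cup\{\bot\}$ embeds in every member. Its Fraïssé limit [Ho, §7.1] is a countable model of $T^*$ with $P$-part $M$. This proves (1).

For (2), identify the two $P$-parts by the given isomorphism. Starting from $M\cup\{\bot\}$, go back and forth using the extension property.

For (3), eliminate quantifiers. On tuples from $P$, every term other than a variable has value $\bot$. So a quantifier-free formula reduces effectively to an $L_T$-formula.

Every finite tuple in a model of $T^*$ lies in a member of $\mathcal K(M)$, so $T^*\vdash U$. Conversely, for countable $M\models T$, every member of $\mathcal K(M)$ embeds in the Fraïssé limit and so satisfies the universal consequences of $T^*$. By Lemma 3.2(c) and the Löwenheim–Skolem theorem, countable $M$ suffice in the definition of $U$. ∎

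**Lemma 5.2.** *Every model of $T^*$ satisfies the following.*

* **(R1)** *$I$ is a nonempty dense linear order without endpoints.*
* **(R2)** *If $s<u$, then $X^s_u$ has at least two elements.*
* **(R3)** *Every element whose support lies below $u$ is a value of $\nu$ on $X_u^3$.*
* **(R4)** *If $a\in X_t$ and $u>t$, then some link from $u$ to $t$ has parameter $a$.*
* **(R5)** *Every link $\ell$ from $u$ to $t$ maps $\operatorname{dom}\ell$ onto $X_t$.*

*Proof.* Use the extension property. For (R1), insert trivial layers.

For the others, let $C$ be the substructure generated by the given elements and levels. In (R3), include also some level below $u$. In (R5), the generators are $\ell$ and the element of $X_t$ that needs a preimage. The top level of $C$ is $u$, and its layer is trivial except for the link $\ell$ in (R5). Lemma 4.2, applied to $C_{<u}$, gives an extension of $C$ containing the required elements. ∎

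Note that (R1) and (R2) make every $X_u$ infinite.

**Lemma 5.3.** *Modulo $T^*$, every $L$-formula is effectively equivalent to an $L_0$-formula.*

*Proof.* We first define the graphs of the $f_m$ by induction. The graph of $f_2$ is in $L_0$. Let $(\bar x,a)$ be an injective tuple of inputs from one layer. By (R1), (R4), (R5) and (K4), $f_{m+1}(\bar x,a)=y$ holds iff there are a link $\ell$ and inputs $\bar x'$ such that
$$\gamma(\ell)=a,\qquad\ell\bar x'=\bar x,\qquad\ell f_m(\bar x')=y.$$

By quantifier elimination, it remains to treat a quantifier-free formula $\varphi$ with $n\ge0$ variables. Find $m\ge3n+5$ such that $\psi_m$ is
$$w=z_{3,4,5}\ \leftrightarrow\ \varphi(z_{6,7,8},\dots,z_{3n+3,3n+4,3n+5}).$$
Say that an injective $m$-tuple $\bar x$ of inputs from one layer *presents* $(a_1,\dots,a_n)$ if:

* the tags $s,t$ of $x_1,x_2$ satisfy $s<t$;
* $\nu(x_3,x_4,x_5)\in X^s_t$;
* $\nu(x_{3i+3},x_{3i+4},x_{3i+5})=a_i$ for $1\le i\le n$.

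This is an $L_0$-condition. Every $\bar a$ has a presentation, by (R1), (R2), Lemma 4.2 and the extension property.

Every presentation is solvable. If $\varphi(\bar a)$ holds, then $\nu(x_3,x_4,x_5)$ is a solution. Otherwise any other element of $X^s_t$ is a solution, and one exists by (R2). So (K5) gives
$$\varphi(\bar a)\iff\exists\bar x\,\big(\bar x\text{ presents }\bar a\ \wedge\ v(f_m(\bar x))=\nu(x_3,x_4,x_5)\big).$$
The right side is expressible in $L_0$. ∎

## 6. One axiom suffices

Let $L_1$ be the finite language consisting of $L_0$ and the symbols in (L4), with functions represented by their graphs. Let $\sigma_1$ be the conjunction of the following finitely many $L_1$-sentences.

* **(A1)** The rules of §3.1 that concern the symbols of $L_1$. In particular, the graphs are graphs of total functions, each $B_u$ is a Boolean algebra, and the $\varepsilon_u$ and $h_{\ell,\Theta}$ are homomorphisms.
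* **(A2)** Conditions (K2) and (K3), at every level.
* **(A3)** $[E](x,x,x)\wedge[H](x)=0_{\lambda(x)}$ for every input $x$.
* **(A4)** Conditions (R1)–(R5).

These are consequences of $T^*$; for (A3), use (K1) and Lemma 2.2(c). Let $\sigma$ be the $L_0$-sentence obtained from $\sigma_1$ by replacing the symbols outside $L_0$ with their definitions from Lemma 5.3. Then $T^*\vdash\sigma$, and $\sigma$ is computable from an index for $T$.

**Proposition 6.1.** *Every model $N$ of $\sigma$ satisfies $U$.*

*Proof.* Expand $N$ to a model of $\sigma_1$ using the definitions. Suppose that some tuple violates a member of $U$. Choose a level $u_0$ above the supports of its entries. By (R3), the entries are named in layer $u_0$. Since $X_{u_0}$ is infinite, Lemma 2.1(b) gives a run
$$S_0=D_{u_0}^\circ,\qquad S_i=\Theta_i(S_{i-1},a_i)\quad(1\le i\le n),$$
and an element $b$ with $S_n\models H(b)$. The relation $E$ is full throughout the run. Put $G=\{a_1,\dots,a_n,b\}$.

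We construct levels $u_i$, maps $j_i:G\to X_{u_i}$ and points $\omega_i$ of $B_{u_i}$ such that
$$j_i^*S_{\omega_i}=S_i\restriction G.$$
For $i=0$, take the inclusion map and $\omega_0=\varepsilon_{u_0}$, and use (K2).

For $i>0$, choose $u_i>u_{i-1}$. By (R4), there is a link $\ell$ from $u_i$ to $u_{i-1}$ with parameter $j_{i-1}(a_i)$. By (R5), there is a map $j_i:G\to\operatorname{dom}\ell$ with $\ell\circ j_i=j_{i-1}$. Put $\omega_i=\omega_{i-1}\circ h_{\ell,\Theta_i}$. By (K3), in the form (3.1), and by (2.1),
$$j_i^*S_{\omega_i}=j_{i-1}^*\Theta_i\big(S_{\omega_{i-1}},j_{i-1}(a_i)\big)=\Theta_i(S_{i-1}\restriction G,\ a_i)=S_i\restriction G.$$

Now put $x=j_n(b)$. Then $\omega_n([E](x,x,x)\wedge[H](x))=1$, which contradicts (A3). ∎

**Proposition 6.2.** *Every model $N$ of $\sigma$ is the $L_0$-reduct of a model of $T^*$.*

*Proof.* By Propositions 6.1 and 5.1, $N$ satisfies all universal $L_0$-consequences of $T^*$. By compactness, $N$ is an $L_0$-substructure, in the ordinary sense, of some $N^*\models T^*$. (The $P$-part of $N^*$ may be larger.) By (A1), the set $N$ is closed under the functions of $N^*$ whose graphs belong to $L_0$.

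We check the Tarski–Vaught condition for the subset $N$ of the $L$-structure $N^*$.

*Step 1: $N$ is closed under every $f_m$.* This holds for $m=2$. Assume it for $m$, and let $(\bar x,a)$ be an injective $(m+1)$-tuple of inputs from one layer of $N$. By (R1), (R4) and (R5) in $N$, there are a link $\ell\in N$ with parameter $a$ and a tuple $\bar x'$ in $N$ with $\ell\bar x'=\bar x$. By (K4) in $N^*$ and the induction hypothesis,
$$f_{m+1}(\bar x,a)=\ell f_m(\bar x')\in N.$$

*Step 2: if $\bar a$ lies in $N$ and an input of $N^*$ satisfies $\psi(\bar a,w)$, then so does an input in $N$.* We may assume that $\psi$ is quantifier-free. Suppose the given input has tag $s^*$ and level $t^*$.

The supports of the entries of $\bar a$ lie in $N$. By (R1), choose levels $s<t$ in $N$ with the same order type over these supports as $s^*<t^*$. The structures $\langle\bar a,s,t\rangle$ and $\langle\bar a,s^*,t^*\rangle$, computed in $N^*$, arise from $\langle\bar a\rangle$ by inserting trivial layers at the same positions. So they are isomorphic over $\langle\bar a\rangle$. By quantifier elimination, some input of $N^*$ with tag $s$ and level $t$ satisfies $\psi(\bar a,w)$.

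Choose a level $u\in N$ above $t$ and above the supports of the entries of $\bar a$. Working in $N$, choose $x_1\in X^s_u$ and $x_2\in X^t_u$, and use (R3) to choose a triple in $X_u$ naming each entry of $\bar a$. List all these inputs without repetition, starting with $x_1,x_2$.

Each entry of $\bar a$ is now some $\nu(x_i,x_j,x_k)$. Substituting the corresponding variables $z_{ijk}$ into $\psi$ gives a formula that equals $\psi_m$ for arbitrarily large $m$. Choose such an $m$ at least as large as the length of the list. Extend the list to an injective $m$-tuple $\bar x$ of inputs of level $u$ in $N$.

The tuple $\bar x$ has a solution in $N^*$. Adjoining that solution to $\langle\bar c,s,t\rangle$ adds no levels, so $\bar x$ is solvable. By (K5) in $N^*$, the element $v(f_m(\bar x))$ is a solution. It belongs to $N$ by Step 1.

*Step 3: arbitrary witnesses.* Suppose $N^*\models\exists z\,\varphi(\bar a,z)$, with $\bar a$ in $N$. By (R1) and (R3) in $N^*$, there are inputs $w_1,w_2,w_3$ satisfying $\varphi(\bar a,\nu(w_1,w_2,w_3))$. Three applications of Step 2 give such inputs in $N$. Their value under $\nu$ lies in $N$.

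Hence $N$ is the universe of an elementary substructure of $N^*$. ∎

**Proof of Theorem 1.1.** By Proposition 6.2, the models of $\sigma$ are exactly the $L_0$-reducts of models of $T^*$. Lemma 5.3 supplies the $L_0$-formulas defining $P(N)$. Assertions (1)–(3) follow from Proposition 5.1. All models are infinite by (R1). ∎

Corollary 1.2 follows at once.

## 7. Proof of Corollary 1.3

**(a)** Complete finitely axiomatizable theories are decidable, so $\mathsf V_{\rm dec}\subseteq\mathsf V_{\rm fa}$.

Conversely, suppose $\varphi\notin\mathsf V(T_0)$ for a decidable theory $T_0$. Then the negation of some instance of $\varphi$ is consistent with $T_0$. Every consistent decidable theory has a decidable completion. So the substituted formulas define, in a model of a suitable completion, a structure $M_0\models\neg\varphi$ in the finite language of $\varphi$ whose equality-free theory is decidable.

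In a finite relational language, indistinguishability of two elements by the basic relations is definable without equality. The quotient of $M_0$ by this relation therefore satisfies $\neg\varphi$ and has a decidable theory with equality. Add a constant $c$ and take a decidable completion $T$ of that theory.

Theorem 1.1, applied to $T$, gives a sentence $\sigma$ axiomatizing a complete theory $F$. In $N\models F$, the map that fixes $P$ pointwise and sends everything else to $c$ is a definable surjection $N\to P(N)$. Pull the relations of $P(N)$ back along it. Pullback along a surjection preserves equality-free sentences, so the resulting definable relations on $N$ falsify $\varphi$. Hence $\varphi\notin\mathsf V(F)$.

Thus $\mathsf V_{\rm fa}=\mathsf V_{\rm dec}$, and this set is $\Pi^0_3$-complete by [HTW, §4].

**(b)** Schmerl [Sc] constructed, for each c.e. degree $\mathbf a$, a decidable $\aleph_0$-categorical theory $T$ with $\mathrm{RN}_T$ of degree $\mathbf a$. Let $F$ be axiomatized by the corresponding $\sigma$. Then $F$ is decidable and $\aleph_0$-categorical. For such theories, $\mathsf V(F)\equiv_{\rm T}\mathrm{RN}_F$ by [HTW, §3.1]. It remains to prove $\mathrm{RN}_F\equiv_{\rm T}\mathrm{RN}_T$.

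For a decidable $\aleph_0$-categorical theory, the value $\mathrm{RN}(n)$ lets us compute formulas isolating all the $n$-types. We search for that many consistent, pairwise inconsistent formulas.

Given such a list for $F$, count the formulas that imply that all their variables lie in $P$. By Theorem 1.1(3), this count is $\mathrm{RN}_T(n)$.

Conversely, by quantifier elimination, the type of an $n$-tuple $\bar a$ in a model of $F$ is determined by two things:

* the shape of $\langle\bar a\rangle$, with the positions of the entries of $\bar a$ marked;
* the $L_T$-type of the tuple of entries of $\bar a$, and values of $\nu$ in $\langle\bar a\rangle$, that lie in $P$.

Lemma 3.1 bounds the size of the shape and the length of this tuple. So $\mathrm{RN}_T$ computes a finite list of formulas that covers all $n$-tuples and in which each formula is inconsistent or isolates a type of $F$. Use the decidability of $F$ to discard the inconsistent formulas and the duplicates. The number remaining is $\mathrm{RN}_F(n)$.

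**(c)** Lempp and Slaman [LS] proved that, for complete decidable theories, being $\aleph_0$-categorical is $\Pi^0_3$-complete and being Ehrenfeucht is $\Pi^1_1$-complete; see also [Iv]. The computable map $T\mapsto\sigma$ preserves completeness and the number of countable models, so both lower bounds pass to single sentences. The upper bounds pass to sentences as well. It is a $\Pi^0_2$ condition that a sentence axiomatizes a consistent complete theory, and in that case a decision procedure is obtained uniformly.

**(d)** Ehrenfeucht's classical complete theories with exactly $n$ countable models, for $n\ge3$, are decidable. Apply Corollary 1.2 to them. The second assertion holds because $\sigma$ and $T$ have the same number of countable models. ∎

## References

[CHL] G. Cherlin, L. Harrington and A. H. Lachlan, $\aleph_0$-categorical, $\aleph_0$-stable structures, *Ann. Pure Appl. Logic* 28 (1985), 103–135.

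[CV] W. Craig and R. L. Vaught, Finite axiomatizability using additional predicates, *J. Symbolic Logic* 23 (1958), 289–308.

[Ha1] W. Hanf, Model-theoretic methods in the study of elementary logic, in *The Theory of Models*, North-Holland, 1965, 132–145.

[Ha2] W. Hanf, The Boolean algebra of logic, *Bull. Amer. Math. Soc.* 81 (1975), 587–589.

[HTW] D. R. Hirschfeldt, H. Towsner and S. Weinstein, The complexity of the set of validities of a theory, arXiv:2506.08901 (2025).

[Ho] W. Hodges, *Model Theory*, Cambridge University Press, 1993.

[Iv] A. Ivanov, Complexity of countable categoricity in finite languages, arXiv:1101.3792 (2011).

[Kl] S. C. Kleene, Finite axiomatizability of theories in the predicate calculus using additional predicate symbols, in *Two Papers on the Predicate Calculus*, Mem. Amer. Math. Soc. 10 (1952).

[LS] S. Lempp and T. A. Slaman, The complexity of the index sets of $\aleph_0$-categorical theories and of Ehrenfeucht theories, in *Advances in Logic*, Contemp. Math. 425, Amer. Math. Soc., 2007, 43–47.

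[Pe] M. G. Peretyat'kin, *Finitely Axiomatizable Theories*, Consultants Bureau, New York, 1997.

[Sc] J. H. Schmerl, A decidable $\aleph_0$-categorical theory with a non-recursive Ryll-Nardzewski function, *Fund. Math.* 98 (1978), 121–125.

[Va] R. L. Vaught, Sentences true in all constructive models, *J. Symbolic Logic* 25 (1960), 39–53.
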